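\documentclass[12pt, leqno]{article}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\ren}{\mathbb{R}^n}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\cV}{{\cal V}}
\newcommand{\cA}{{\cal A}}
\newcommand{\cQ}{{\cal Q}}
\newcommand{\cI}{{\cal I}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\pf}{\noindent{\sl Proof. }}
\newcommand{\step}[1]{\medskip\noindent$\bullet$ {\bf #1}}
\def\qed{\hfill$\square$\par\medskip}

\begin{document}
\title{\textbf{Regularity of the free boundary\\ in porous medium flow with fractional pressure}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the free boundary $\partial\{u>0\}$ of solutions of
$$
\partial_t u=\nabla\cdot(u\nabla p),\qquad p=(-\Delta)^{-s}u,\qquad x\in\ren .
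$$
For all $n\ge2$ and $0<s<1$ we prove that flat free boundaries are $C^{1,\alpha}$, for any $\alpha<1-s$. We then treat large data supported on smooth sets of arbitrary shape and topology. If $n=2$ or $3$ and $s\le 1/(n+1)$, then at almost every time the free boundary is a $C^{1,\alpha}$ hypersurface outside a closed set of Hausdorff dimension at most $n-2+2s$.
\end{abstract}

\section{Introduction}

This paper is about the interfaces of the nonlocal diffusion model
\begin{equation}\label{eq}
\partial_t u=\nabla\cdot(u\nabla p),\qquad p=(-\Delta)^{-s}u,\qquad 0<s<1,
\end{equation}
posed in $\ren$, $n\ge2$. The unknown $u\ge0$ is a density that moves with the Darcy velocity $-\nabla p$, and the pressure is its Riesz potential. Caffarelli and V\'azquez \cite{CV} constructed bounded weak solutions and showed that they propagate with finite speed. Compactly supported data therefore give rise to a positivity set and a free boundary,
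$$
\Omega(t)=\{x: u(x,t)>0\},\qquad \Gamma(t)=\partial\Omega(t).
$$

The regularity of $\Gamma(t)$ is one of the questions left open in \cite{CV}. Several of the others have been answered. The solutions are H\"older continuous \cite{CSV,CV3}, and they converge to a self-similar profile \cite{CV2} of the form $(R^2-|x|^2)_+^{1-s}$, see \cite{BIK}. For $n=1$, $s=1/2$ the flow is a free convolution, and the edge of the support can be studied by complex analysis \cite{Bi}. In several dimensions we know of no result on the differentiability of $\Gamma(t)$ beyond explicit solutions. The comparison principle fails, see \cite{dTGJ} for a recent account, so the usual methods are not available.

We prove two results. Theorem \ref{thm.flat} is local and holds for all $n\ge2$ and $0<s<1$: if a solution is close to the profile $(x_n)_+^{1-s}$ in a cylinder that moves with the flow, then its free boundary is $C^{1,\alpha}$. Theorem \ref{thm.main} has no smallness, symmetry or convexity assumption, and it allows components to collide and holes to close. It says that for $n=2,3$ and $s\le1/(n+1)$, at almost every time, $\Gamma(t)$ is $C^{1,\alpha}$ outside a closed set of dimension at most $n-2+2s<n-1$.

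\medskip

\noindent{\sc The limit exponents.} (1) For $s=0$ we have the porous medium equation. Its interface is H\"older continuous \cite{CF}. It is Lipschitz and then $C^{1,\alpha}$ for large times under a nondegeneracy assumption \cite{CVW,CW}. Smoothness is studied in \cite{DH,Ko}, and flatness implies smoothness \cite{KKV}; see \cite{LWZ} for recent work. In that case the speed of the front is the local slope of $u$. For $s>0$ the speed is decided by the large scales, and it has to be removed before we can see any smoothing.

\noindent(2) For $s=1$ the boundary of a patch of constant density keeps its regularity \cite{BGLV}, but it gains none, since the motion can be reversed. In between, a wrinkle of frequency $\xi$ on a flat front decays at a rate proportional to $|\xi|^{1-s}$.

\medskip

Three observations replace the comparison principle. First, comparison from above with an almost flat profile does hold, because the mass that lies beyond the tangent plane pushes the front back. Together with conservation of mass, this one-sided information is enough to improve flatness. Second, in a range of $s$ there is a lower bound for $\Delta p$, in the spirit of Aronson and B\'enilan \cite{AB}, and the flow is strictly compressive wherever the solution is not flat. Third, the positivity set is carried by the flow, so that $\int_{\Omega(t)}u^{-\theta}dx$ controls the total compression, with a weight that is large near the front.

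We borrow several devices. The compactness approach to flatness follows \cite{DS} and, in keeping track of all larger scales, \cite{CRS}. Moving frames were used in \cite{CVas,CSV}. The contact analysis develops that of \cite{CV}.

\medskip

\noindent{\bf Organization of the paper.} Sections \ref{sec.basic} and \ref{sec.contact} contain the tools. Section \ref{sec.lin} classifies the ancient solutions of the linearized problem, and Section \ref{sec.flat} proves the flatness theorem. Compression is studied in Section \ref{sec.ab} and partial regularity in Section \ref{sec.main}. The Appendix proves that a certain quadratic form is positive. We end with comments on what remains open.

\medskip

\noindent{\bf Notation.} We put $\sigma=1-s$ and $L=(-\Delta)^\sigma$, so that $\Delta p=-Lu$. We have $p=K*u$, where for some $\kappa>0$ and all $z\ne0$
$$
\nabla K(z)=-\kappa z|z|^{-n-2\sigma},\qquad \Delta K(z)=2\sigma\kappa|z|^{-n-2\sigma}.
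$$
We write $x=(x',x_n)$, $\jb{x}=(1+|x|^2)^{1/2}$ and $\|w\|_*=\int|w|\jb{x}^{-n-2\sigma}dx$. The set $\{u>0\}$ in space-time is $\Omega$, and $v=u^{1/\sigma}$. For an affine function $\ell$ we put $U_\ell=(\ell_+)^\sigma$. Negative powers such as $x_n^{-s}$ and $u^{-\theta}$ are taken to be zero where the base is not positive.

\section{Basic estimates}\label{sec.basic}

\noindent{\bf Definition.} A solution is a nonnegative distributional solution of \eqref{eq} that belongs to $L^\infty_t(L^1_x\cap L^\infty_x)\cap L^2_tH^\sigma_x$ and is H\"older continuous, on every compact interval of time.

\smallskip

For bounded, compactly supported data, the solutions constructed in \cite{CV} have these properties for $t>0$. The $H^\sigma$ bound is their first energy estimate, and it holds up to $t=0$. H\"older continuity is the main result of \cite{CSV} and, for $s=1/2$, of \cite{CV3}.

\step{Moving frames.} Fix a smooth probability density $\Theta$ supported in $B_{1/8}(e_n/4)$. An {\sl $r$-path} is a solution of
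$$
X'(t)=-\int\Theta(y)\,\nabla p(X(t)+ry,t)\,dy .
$$
This vector field is smooth in $x$ and continuous in $t$. Given an $r$-path and $\tau>0$, the function
\begin{equation}\label{scale}
\widetilde u(x,t)=\tau r^{-2\sigma}\,u(X(t_0+\tau t)+rx,\ t_0+\tau t)
\end{equation}
solves
\begin{equation}\label{frame}
u_t=\nabla\cdot(u\,\cV u),\qquad \cV w=\nabla K*w-\int\Theta\,(\nabla K*w)\,dy .
\end{equation}
If $R\ge1$ and $w=0$ in $B_{2R}$, then $|\cV w|\le CR\|w\|_*$ in $B_R$. Thus $\cV w$ makes sense whenever $\|w\|_*<\infty$. We have $\nabla\cdot\cV w=-Lw$ and $\cV1=0$.

\step{Half-space solutions.} It is classical that $L(x_n)_+^\sigma=-c\,(-x_n)^{-\sigma}$ with $c>0$. Hence
\begin{equation}\label{half}
\cV U_\ell=\mbox{const}-c_\ell\,(\ell_-)^s\,\nabla\ell,\qquad c_\ell\ge0,
\end{equation}
and the constant is zero if $\ell\ge0$ on $\supp\Theta$. So $U_\ell$ is a stationary solution up to a translation. Differentiating with respect to $\ell$ we get, for every affine function $a$,
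\begin{equation}\label{half2}
L(a\,\ell^{-s})=0\ \mbox{ in }\{\ell>0\},\qquad \cV(a\,x_n^{-s})=0\ \mbox{ in }\{x_n>0\}.
\end{equation}

\step{The quadratic term.} Let $\vp$ be supported in $B_R$, $R\ge1$, with $R|\nabla\vp|+R^2|D^2\vp|\le1$, and let $w_1=w\chi_{B_{2R}}$. We symmetrize the interaction of $w_1$ with itself. This gives the kernel $\frac12\nabla K(x-y)\cdot(\nabla\vp(x)-\nabla\vp(y))$, which is bounded by $CR^{-2}K(x-y)$. The other terms are estimated directly, and we obtain
\begin{equation}\label{quad}
\Big|\int w\,\nabla\vp\cdot\cV w\,dx\Big|\le C\Big(\|w\|_*+R^{-2}\big\|K*|w_1|\big\|_\infty\Big)\int_{B_{2R}}|w|\,dx .
\end{equation}
The symmetrized kernel is locally integrable. Consequently, solutions of \eqref{frame} bounded by $C\jb{x}^b$, $b<2\sigma$, have a subsequence that converges weakly, uniformly in $t$, and the limit satisfies the symmetrized weak form of \eqref{frame}.

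\step{Renormalization.} For $F\in C^{1,1}$,
\begin{equation}\label{renorm}
\partial_tF(u)=\nabla\cdot(F(u)\cV u)-\big(F(u)-uF'(u)\big)\,\Delta p .
\end{equation}
The last product is a pairing of $H^\sigma$ with $H^{-\sigma}$. To prove \eqref{renorm}, mollify at scale $\delta$. As in \cite{CET}, the divergence of the commutator is bounded in $L^1_x$ by
$$
C\delta^{-1}\sup_{|z|\le\delta}\|u(\cdot+z)-u\|_2\ \sup_{|z|\le\delta}\|\nabla p(\cdot+z)-\nabla p\|_2 .
$$
This tends to zero in $L^1_t$, because $u\in L^2_tH^\sigma$, $\nabla p\in L^2_t\dot H^s$ and $\sigma+s=1$.

\begin{lem}\label{lem.int}
The functions $u_t$, $\nabla u$ and $D^2p$ are continuous in $\Omega$.
\end{lem}

\pf Suppose that $u$ is $C^\beta$ in $x$ near a point of $\Omega$, with $\beta<1$, $\beta\ne2\sigma$, and put $\beta'=\min\{\beta,2\sigma\}$. For $(x_0,t_0)$ near that point and $r$ small, apply \eqref{scale} with $\tau=r^{2\sigma}$ and $X(t_0)=x_0$. For $-T\le t\le0$, $T=\log^2r$, the path moves by $o(1)$. Hence $a(t)=\widetilde u(0,t)\ge c>0$, and $w=\widetilde u-a$ satisfies $|w|\le Cr^\beta|x|^\beta$ and $\|w\|_*\le Cr^{\beta'}$. The equation reads
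$$
\widetilde u_t=-a(t)L\widetilde u+\nabla\cdot(w\cV w).
$$
Let $\vp_0$ be the kernel of a Littlewood--Paley projection. The test function $\vp(t)=\exp(-(\int_t^0a)L)\vp_0$ decays exponentially in the Schwartz class as $t\to-\infty$. Applying \eqref{quad} to its dyadic pieces we get
$$
\Big|\int u(x_0+ry,t_0)\vp_0(y)\,dy\Big|\le Ce^{-cT}+Cr^{\beta+\beta'} .
$$
So $u$ is $C^\gamma$ in $x$ in a smaller neighborhood, for every $\gamma<\beta+\beta'$. In finitely many steps the exponent exceeds $\max\{1,2\sigma\}$. The lemma follows by interpolation and from the equation. \qed

The next result is a variant of a De Giorgi lemma of \cite{CSV}. We need it with heavier tails.

\begin{lem}\label{lem.pos}
Let $0<c<c'$, let $B$ be a ball, and let $u_k$ solve \eqref{frame} for $t_1<t\le t_2$, with $\sup_Bu_k$ and $\|u_k(t)\|_*$ bounded. If the measure of $\{u_k<c'\}$ in $B\times(t_1,t_2)$ tends to zero, then $u_k\ge c$ on each compact subset of $B\times(t_1,t_2]$ for large $k$. Likewise, if a solution in $L^2(0,T;H^\sigma)$ has data $u_0\ge c'$ in $B$, then $u\ge c$ on each compact subset of $B$ for a short time.
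\end{lem}

\pf Take levels $c_j=c+2^{-j}(c'-c)$ and nested cylinders $Q_j$ with gaps of order $2^{-j}$. Let $\zeta$ be a cutoff that equals 1 on $Q_{j+1}$ and vanishes halfway to the parabolic boundary of $Q_j$. Put $f=(c_j-u)_+$ and $q=(u-c_j)_+$. By approximation we may use \eqref{renorm} with $F(u)=c_j-u+u\log(u/c_j)$ for $u<c_j$, and $F=0$ otherwise. Then $F$ is comparable to $f^2$ and $F-uF'=f$, so
$$
\frac d{dt}\int\zeta^2F+\int\zeta^2f\,\Delta p=\int F\,(\partial_t\zeta^2-\cV u\cdot\nabla\zeta^2).
$$
We write $\cV u$ and $\Delta p$ as integrals of $u(y)-u(x)$, and split them at $|x-y|=\rho$, a small multiple of $2^{-j}$. The far parts are bounded by $C4^j$. Where $f(x)>0$ we have $u(y)-u(x)=q(y)+f(x)-f(y)$. After symmetrization, the near part of $\int\zeta^2f\Delta p$ is at least a positive multiple of
$$
\iint_{|x-y|<\rho}\zeta(x)^2\,\frac{(f(x)-f(y))^2+f(x)q(y)}{|x-y|^{n+2\sigma}}\,dxdy,
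$$
up to an error bounded by $C^j$ times the measure of $\{f(t)>0\}$ in $Q_j$. The near part of the transport term has the numerator $f(x)\zeta|\nabla\zeta||x-y|\,(q(y)+|f(x)-f(y)|)$. By Young's inequality it is absorbed, with an error of the same kind, since $|x-y|^{2-n-2\sigma}$ is locally integrable. With $A_j=|\{u<c_j\}\cap Q_j|$ we arrive at
$$
\sup_t\|\zeta f\|_2^2+\int\|\zeta f\|_{H^\sigma}^2dt\le C^{j+1}A_j .
$$
The Sobolev inequality gives $A_{j+1}\le C^{j+1}A_j^{1+2\sigma/n}$, so $A_j\to0$ if $A_0$ is small. For the last assertion no cutoff in time is needed, and $A_0$ is small because the time interval is short. \qed

\section{Contact analysis. Persistence of vacuum}\label{sec.contact}

In $\Omega$ the function $v=u^{1/\sigma}$ satisfies $v_t=\nabla v\cdot\cV u-\sigma^{-1}vLu$. Given a point $x_0$ and an affine function $\ell$, we therefore put
\begin{align*}
J[w]&=\nabla\ell\cdot\cV w(x_0)-\sigma^{-1}\ell(x_0)\,Lw(x_0),\\
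J_1[w]&=\kappa\int_{B_1(x_0)}\frac{(\ell(x_0)+\ell(y))\,(w(y)-w(x_0))}{|y-x_0|^{n+2\sigma}}\,dy .
\end{align*}
The second expression is the singular part of the first one. If $x_0$ and $\ell$ are bounded, then $|J[w]-J_1[w]|\le C(\|w\|_*+|w(x_0)|)$. The next lemma covers contact at the free boundary as well as in $\Omega$.

\begin{lem}\label{lem.contact}
Let $u$ solve \eqref{frame} and be continuous on $Q=\overline B\times[t_1,t_2]$, and let $\Phi$ be smooth. Assume that $v\le\Phi$ at the points of $\Omega\cap Q$ that have $t=t_1$ or lie within distance $1$ of the lateral boundary, and that $m=\sup_{\Omega\cap Q}(v-\Phi)>0$. Then there is a point $(x_0,t_0)\in\overline{\Omega\cap Q}$, at distance at least $1$ from the lateral boundary, where
$$
v=\Phi+m,\qquad \Phi_t\le J[u],\qquad J_1[u]\le C .
$$
Here $\ell$ is the tangent of $\Phi(\cdot,t_0)+m$ at $x_0$, and $C$ depends only on $n$, $s$ and bounds for $u$, $\nabla\Phi$, $D^2\Phi$ in $Q$.
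\end{lem}

\pf For small $\delta>0$ the function $v+\delta\log u-\Phi$ attains its maximum over $\Omega\cap Q$ at a point $(x,t)$ outside the excluded region. As $\delta\to0$, a subsequence of these points converges to a point $(x_0,t_0)$ where $v=\Phi+m$. Put $\lambda=v(x,t)/\sigma+\delta$. At $(x,t)$ we have $\lambda\nabla\log u=\nabla\Phi$ and $\lambda\partial_t\log u\ge\Phi_t$. By Lemma \ref{lem.int},
\begin{equation}\label{pen}
\Phi_t\le\nabla\Phi\cdot\cV u-\lambda Lu .
\end{equation}
The singular part of the right-hand side is the integral of
$$
\kappa\,(\nabla\Phi\cdot z+2\sigma\lambda)\,(u(x+z)-u(x))\,|z|^{-n-2\sigma}.
$$
For $|z|\le c\lambda$ the first factor is positive, and maximality gives
$$
u(x+z)-u(x)\le u(x)\big(\nabla\Phi\cdot z/\lambda+C|z|^2/\lambda^2\big).
$$
Since $u(x)\le\lambda^\sigma$, this region contributes at most $C\lambda^s$. For $c\lambda\le|z|\le1$, maximality shows that either $u(x+z)\le u(x)$ or $v(x+z)\le v(x)+C|z|$. In both cases $u(x+z)\le C|z|^\sigma$. So the ball $|z|<\rho$ contributes at most $C(\lambda+\rho)^s$.

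If $u(x_0,t_0)>0$, we pass to the limit in \eqref{pen} by continuity. If not, then $\lambda\to0$. We pass to the limit in the region $|z|>\rho$ and then let $\rho\to0$. The integral $J_1[u]$ converges absolutely in this case, because $\ell(x_0)=0$ and $u(y)\le C|y-x_0|^\sigma$. \qed

\begin{cor}\label{cor.vac}
Let $u$ solve \eqref{frame} with $u\le\Lambda\jb{x}^{2\sigma}$ and $\|u(t)\|_*\le\Lambda$, and let $\rho\ge\delta\jb{y}$. If $u(t_1)=0$ in $B_\rho(y)$, then $u(t)=0$ in $B_{\rho/4}(y)$ for $0\le t-t_1\le c/\Lambda$, where $c=c(n,s,\delta)$.
\end{cor}

\pf Scale so that $\Lambda=1$, $\rho=2$, $y=0$. Then $u$ is bounded in $B_3$, and so are the nonsingular parts of $\cV u$ and $Lu$. Take $\Phi=A(|x|^2-1+A'(t-t_1))$, with $A$ so large that $v\le\Phi$ for $2\le|x|\le3$. If $v>\Phi$ somewhere in $\Omega$, Lemma \ref{lem.contact} gives $AA'\le C(A)$, which is false for large $A'$. Hence $u=0$ where $\Phi<0$. \qed

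\section{Flat fronts I. The linearized equation}\label{sec.lin}

The linearization at $(x_n)_+^\sigma$ is $\omega_t=\nabla\cdot((x_n)_+^\sigma\,\cV\omega)$. We consider signed measures $\omega(t)$ on $\{x_n\ge0\}$, weakly continuous in $t$. For a Schwartz function $\vp$ on the closed half-space, the equation means that
\begin{equation}\label{lin}
\frac d{dt}\int\vp\,d\omega=-\int(x_n)_+^\sigma\nabla\vp\cdot\cV\omega\,dx=:\int\Psi_\vp\,d\omega .
\end{equation}
The function $\Psi_\vp$ is continuous and $O(\jb{x}^{-n-2\sigma})$. If $\int\vp\,x_n^{-s}dx=0$, the constant in $\cV$ drops out and
$$
\Psi_\vp=\cA\vp:=(-\Delta)^{-s}\,\nabla\cdot((x_n)_+^\sigma\nabla\vp).
$$

\begin{thm}\label{thm.liou}
Let $0<\alpha<\sigma$ and let $\omega$ solve \eqref{lin} for $t\le0$. Assume that there are affine functions $a_t$, locally bounded in $t$, such that
\begin{equation}\label{growth}
|\omega(t)-a_t\,x_n^{-s}|(B_R)\le CR^{n+\sigma+\alpha}\qquad\mbox{for }R\ge1+|t|^{1/\sigma}.
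\end{equation}
Then $\omega=a\,x_n^{-s}$, where $a$ is affine and independent of $t$.
\end{thm}

\pf By \eqref{half2} it is enough to show that $\omega(t)$ has this form at each time. We only use test functions with $\int\vp\,x_n^{-s}dx=0$. For these the equation is invariant under translations and reflections of $x'$.

\step{Nonzero tangential frequencies.} Let $\lambda=|\xi|>0$ and $\vp_j=e^{i\xi\cdot x'}x_n^je^{-\lambda x_n}$. Then
$$
\nabla\cdot((x_n)_+^\sigma\nabla\vp_j)=x_n^{-s}\big(j(j-s)\vp_{j-1}-\lambda(2j+\sigma)\vp_j\big).
$$
The Fourier transform of $x_n^{j-s}e^{-\lambda x_n}\chi_{\{x_n>0\}}$ is $\Gamma(j+\sigma)(\lambda+ik)^{-j-\sigma}$. Multiplied by $(\lambda^2+k^2)^{-s}$ it becomes $\Gamma(j+\sigma)(\lambda+ik)^{-j-1}(\lambda-ik)^{-s}$. For $x_n>0$ the inverse transform is given by the residue at $k=i\lambda$. It follows that, in the half-space, $\cA$ acts on the span of $\vp_0,\dots,\vp_j$ as a triangular matrix that is smooth in $\lambda$. Its diagonal entries are
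$$
-2^{-s}(2j+\sigma)\,\Gamma(j+\sigma)\,\lambda^\sigma/j!<0 .
$$
Let $\vp=\int\chi(\xi)\vp_j\,d\xi$ with $\chi\in C_c^\infty(\mathbb R^{n-1}\setminus\{0\})$. Then $e^{T\cA}\vp$ decays exponentially in the Schwartz class, and it is orthogonal to the functions $a\,x_n^{-s}$. By \eqref{growth},
$$
\int\vp\,d\omega(t)=\int e^{T\cA}\vp\,d\omega(t-T)\to0\qquad\mbox{as }T\to\infty .
$$
Now let $\chi$ be supported near $\xi_0\ne0$, and let $\mu$ be close to $|\xi_0|$. Expanding $e^{(\lambda-\mu)x_n}$ in powers of $x_n$, we may replace $x_n^je^{-\lambda x_n}$ by $e^{-\mu x_n}$. By uniqueness for the Laplace transform, the Fourier transform of $\omega(t)$ in $x'$ is supported at $\xi=0$. So $\omega(t)$ is a polynomial in $x'$. By \eqref{growth} its degree is at most two, and the coefficients of degree $j$ are measures with variation $O(R^{1+\sigma+\alpha-j})$ on $[0,R]$.

\step{Solutions independent of $x'$.} We write $x$ for $x_n$, and $\cA$ is now the one-dimensional operator. The classical formula for $Lx_+^\beta$ gives, for $x>0$ and $-\sigma<\operatorname{Re}z<0$,
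$$
\cA x^z=-\frac z{z+\sigma}\,Lx_+^{z+\sigma}=-\frac{\Gamma(z+\sigma)\Gamma(\sigma-z)}{\Gamma(z)\Gamma(-z)}\,x^{z-\sigma}.
$$
Put $G_\tau=\tau^{-\sigma}e^{-x/\tau}=\frac1{2\pi i}\int\Gamma(-z)\tau^{-\sigma-z}x^zdz$. Then
$$
\cA G_\tau=\frac\sigma{\Gamma(s)}\int_0^\infty(G_{\tau+h}-G_\tau)\,\frac{dh}{h^{1+\sigma}},
$$
because both sides equal $-\frac1{2\pi i}\int\frac{\Gamma(-z)\Gamma(z+2\sigma)}{\Gamma(z+\sigma)}\tau^{-2\sigma-z}x^zdz$. The operator on the right generates the $\sigma$-stable subordinator in the variable $\tau$.

The function $\partial_\tau^2G_\tau$ is orthogonal to $x^{-s}$ and $x^{1-s}$. Hence $N(\tau,t)=\int\partial_\tau^2G_\tau\,d\omega(t)$ satisfies
$$
|N(\tau,t)|\le C\tau^{-2-\sigma}(1+\tau+|t|^{1/\sigma})^{1+\sigma+\alpha},\qquad
N(\tau,t)=\mathbb E\,N(\tau+T^{1/\sigma}S,\,t-T),
$$
where $S>0$ has the standard $\sigma$-stable law. All negative moments of $S$ are finite, so the expectation is $O(T^{(\alpha-1)/\sigma})$. Thus $N=0$. This says that $\int e^{-x/\tau}d\omega(t)$ is a combination of $\tau^\sigma$ and $\tau^{1+\sigma}$, that is, $\omega(t)=(c_0+c_1x)x^{-s}$.

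\step{Conclusion.} The second tangential differences of $\omega$ are solutions independent of $x'$. By the last step and their growth, they vanish. The first differences are then independent of $x'$, and in the same way they are multiples of $x_n^{-s}$. Finally we apply the last step to the part of $\omega$ that is even in $x'$. \qed

\section{Flat fronts II. $C^{1,\alpha}$ regularity}\label{sec.flat}

Here is the first main result. The pointwise hypothesis is needed from one side only.

\begin{thm}\label{thm.flat}
Let $n\ge2$, $0<s<1$ and $0<\alpha<\sigma$. There is $\ve_0=\ve_0(n,s,\alpha)>0$ with the following property. Let $u$ be a solution of \eqref{eq}, written in the frame of a $1$-path, and assume that for $-2\le t\le0$
$$
u\le(x_n+\ve_0)_+^\sigma\ \mbox{ in }B_4,\qquad \|u(t)-(x_n)_+^\sigma\|_*\le\ve_0 .
$$
Then for $-1\le t\le0$ the part of $\Omega(t)$ in $\{|x'|<1,\ |x_n|<1\}$ is the region above a $C^{1,\alpha}$ graph. At each point $x_0$ of the graph there is an affine function $\ell$, with $\ell(x_0)=0$ and $|\nabla\ell-e_n|\le1/100$, such that for $r\le1$
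\begin{equation}\label{expan}
u(t)\le(\ell+Cr^{1+\alpha})_+^\sigma\ \mbox{ in }B_r(x_0),\qquad \int_{B_r(x_0)}|u(t)-U_\ell|\,dx\le Cr^{n+\sigma+\alpha}.
\end{equation}
The constant $C$ and the norm of the graph depend only on $n,s,\alpha$.
\end{thm}

\pf Fix $t_0\in[-1,0]$ and $x_0\in\Gamma(t_0)\cap B_2$. For dyadic $r\le1$ let $X_r$ be the $r$-path through $(x_0,t_0)$. We say that $H(r)$ holds if there is an affine function $\ell_r$, with $|\nabla\ell_r-e_n|\le1/100$ and $|\ell_r(0)|\le r/100$, such that for $t_0-r^\sigma\le t\le t_0$
$$
u(X_r(t)+\cdot,t)\le U_{\ell_r}\ \mbox{ in }B_r,\qquad
\int_{B_r}\big(U_{\ell_r}-u(X_r(t)+\cdot,t)\big)\,dx\le r^{n+\sigma+\alpha},
$$
and, when $r<1$, $|X_r(t)-X_{2r}(t)|\le r/10$.

\smallskip

\noindent{\sl Claim.} There is $r_1=r_1(n,s,\alpha)$ such that the following holds for $r<r_1$. If $H(R)$ holds for $2r\le R\le1$, with $\nabla\ell_R=e_n$ for $R\ge r_1$, then $H(r)$ holds.

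\smallskip

We argue by contradiction, along a sequence of solutions with $r_1\to0$. We scale so that the radius $r$ becomes 1, $(x_0,t_0)$ becomes the origin, and $(x_n)_+^\sigma$ is preserved. Put $\ve=r^\alpha$.

\step{Control of the larger scales.} Let $T\ge2$ be dyadic and $-T^\sigma\le t\le0$. For $T\le R\le1/r$ we have $|X_R-X_T|\le R/10$. The affine functions $\ell_R(\cdot-X_R)$ and $\ell_{2R}(\cdot-X_{2R})$ are comparable to $R$ on $B_{R/100}(X_T+Re_n/3)$, and both profiles approximate $u(t)$ there. So these functions differ by at most $C\ve R^{1+\alpha}$ on $B_R(X_T)$. Summing over the scales, we see that $w_T=u(X_T+\cdot,t)-U_{\ell_T}$ satisfies
\begin{equation}\label{tails}
\int_{B_R}|w_T|\le C\ve R^{n+\sigma+\alpha}\quad(T\le R\le1/r),\qquad
\int_{|x|>1/r}\frac{|w_T|}{|x|^{n+2\sigma}}\le Cr^\sigma=o(\ve),
\end{equation}
with $C$ independent of $T$. At $t=0$ the same comparison gives $|\nabla\ell_2-e_n|\le Cr_1^\alpha$, and $\ell_T-\ell_2=O(\ve)$ for fixed $T$. Thus, along a subsequence, $\ell_2\to x_n+c$, and $c\ge0$ because $0\in\overline{\Omega(0)}$.

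By \eqref{half} and \eqref{tails}, the velocities of $X_1$ and $X_T$ differ by $O(\ve)$ as long as the two paths are close. Hence $X_1-X_T=O(\ve)$ on $[-T^\sigma,0]$ for each fixed $T$. From now on we work in the frame of $X_1$. In it $u\to(x_n+c)_+^\sigma$ in $L^1_{loc}$. Since $u(0,0)=0$, Lemma \ref{lem.pos} gives $c=0$.

\step{Linearization.} Put $w=u-U_{\ell_2}$. On compact sets we have $u\le(\ell_2+C\ve)_+^\sigma$ and $\|w(t)\|_*\le C\ve$. For a test function $\vp$,
$$
\frac d{dt}\int\vp w=-\int U_{\ell_2}\nabla\vp\cdot\cV w-\int w\nabla\vp\cdot\cV U_{\ell_2}-\int w\nabla\vp\cdot\cV w .
$$
The second term is $O(\ve^{1+s})$ by \eqref{half}, because $w=0$ where $\ell_2<-C\ve$. The third one is $o(\ve)$ by \eqref{quad}, because $w$ is locally bounded and small in $L^1_{loc}$. So a subsequence of $w/\ve$ converges weakly, locally uniformly in $t$, to a solution $\omega$ of \eqref{lin}. By \eqref{tails} no contribution is lost at infinity, and \eqref{growth} holds. Theorem \ref{thm.liou} gives $\omega=a\,x_n^{-s}$. With $\bar\ell=\ell_2+\ve a/\sigma$ we get
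\begin{equation}\label{weak0}
(u-U_{\bar\ell})/\ve\rightharpoonup0\qquad\mbox{uniformly for }-2\le t\le0 .
\end{equation}

\step{Contact analysis.} We show that for every $\eta>0$, far enough along the sequence,
\begin{equation}\label{upper}
u\le(\bar\ell+\eta\ve)_+^\sigma\qquad\mbox{in }B_2\times[-1,0].
\end{equation}
We know that $u\le(\bar\ell+C\ve)_+^\sigma$ in $Q=\overline B_4\times[-2,0]$. Take a smooth $\zeta\ge0$ that vanishes on $B_2\times[-1,0]$ and exceeds $C$ for $|x|\ge3$ and for $t=-2$. If \eqref{upper} fails, Lemma \ref{lem.contact} applies to $\Phi=\bar\ell+\ve\zeta$, with $\eta\ve\le m\le C\ve$. Let $(x_c,t_c)$ be the contact point and $\ell$ the tangent. By \eqref{half}, $J[U_\ell]=0$. Since $u-U_\ell$ vanishes at $x_c$ and $\|u-U_\ell\|_*\le C\ve$, we get
\begin{equation}\label{contra}
-C\ve\le\int_{B_1(x_c)}\frac{(\ell(x_c)+\ell(y))\,(u-U_\ell)(y)}{|y-x_c|^{n+2\sigma}}\,dy .
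\end{equation}

Where $\ell(x_c)+\ell(y)<0$ the kernel has the wrong sign. But there $U_\ell=0\le u$, so the integrand is nonpositive. Elsewhere we use $u\le(\ell+C\ve|y-x_c|^2)_+^\sigma$. On the shell where $|y-x_c|$ is comparable to $\rho$, the positive part of the integrand then has integral at most $C\ve(\ell(x_c)+\rho)^\sigma\rho^{2s}$. These terms add up to $O(\ve)$.

On the other hand, let $0\le\chi\le1$ be a standard bump on $B_\rho(x_c+3\rho e_n)$, with $\rho$ small and fixed. On its support $\ell$ is comparable to $\ell(x_c)+\rho$, and $\ell-\bar\ell\ge\ve(\eta-C\rho)\ge\ve\eta/2$. We write $u-U_\ell=(u-U_{\bar\ell})+(U_{\bar\ell}-U_\ell)$ and use \eqref{weak0}. The integrand of \eqref{contra}, multiplied by $\chi$, has integral at most
$$
o(\ve)-c\,\ve\eta\,(\ell(x_c)+\rho)^\sigma\rho^{-2\sigma}\le o(\ve)-c\,\ve\eta\rho^{-\sigma}.
$$
For small $\rho$ this contradicts \eqref{contra}, and \eqref{upper} is proved.

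\step{End of the Claim.} Put $\ell_1=\bar\ell+\eta\ve$. The function $U_{\ell_1}-u$ is nonnegative in $B_2$. We test it with a cutoff and use \eqref{weak0} to get $\int_{B_1}(U_{\ell_1}-u)\le C\eta\ve+o(\ve)\le\ve$ for small $\eta$. The other conditions in $H(r)$ have already been checked. This contradiction proves the Claim.

\step{Iteration.} As $\ve_0\to0$, Lemma \ref{lem.pos} confines $\Gamma(t_0)\cap B_2$ to a strip $|x_n|\le o(1)$, with $u>0$ above it and $u=0$ below it. Also, the paths $X_R$ with $R\ge r_1$ move by $o(1)$. So for small $\ve_0$ the property $H(R)$ holds for $r_1\le R\le1$, with $\ell_R=x_n+o(1)$. By the Claim it holds at all scales.

The functions $\ell_r(\cdot-x_0)$ converge to an affine function $\ell^{x_0}$ that vanishes at $x_0$, with error $Cr^{1+\alpha}$ on $B_r(x_0)$. This proves \eqref{expan}. If $y_0$ is another free boundary point, we compare the two expansions at the scale $4|x_0-y_0|$ and find
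$$
|\ell^{x_0}(y_0)|\le C|x_0-y_0|^{1+\alpha},\qquad |\nabla\ell^{x_0}-\nabla\ell^{y_0}|\le C|x_0-y_0|^\alpha .
$$
Hence each vertical line meets $\Gamma(t_0)$ exactly once in the thin strip, and the graph is $C^{1,\alpha}$. \qed

\section{Compression. A lower bound for $\Delta p$}\label{sec.ab}

From now on we assume that
\begin{equation}\label{range}
0<s\le\frac1{\lceil n/2\rceil+2}.
\end{equation}
For $n=2,3$ this reads $s\le1/(n+1)$. Let $D$ be a bounded open set with smooth boundary, not necessarily connected, and let $d$ be the distance to its complement. We take continuous data with
\begin{equation}\label{data}
c\,d^\sigma\le u_0\le C\,d^\sigma,\qquad Lu_0\le C_0\ \mbox{ in }\ren .
\end{equation}
An example is $u_0=\phi_+^\sigma$, where $\phi$ is any smooth function with $D=\{\phi>0\}$ and $\nabla\phi\ne0$ on $\partial D$. Indeed, $Lu_0$ is bounded in $D$ by \cite{Gr} and negative outside.

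We mollify $u_0$ and solve $u_t=\nu\Delta u+\nabla\cdot(u\nabla p)$. The nonlinear term has order $2\sigma<2$ and the maximum does not increase, so this problem has a global solution that is positive for $t>0$ and lies in every $H^m$. A {\sl vanishing viscosity solution} is any limit of these along a sequence $\nu\to0$. This is the construction of \cite{CV}, with the viscosity removed last. Such limits exist, they are solutions in our sense, and they conserve mass and have compact support.

\begin{thm}\label{thm.ab}
A vanishing viscosity solution satisfies $\Delta p\ge-C_0$ for all $t$.
\end{thm}

The proof compares $u$ with its tangent half-space solution. The remainder is the quadratic form
\begin{equation}\label{Q}
\cQ(f)=\int f(y)\,\frac{y\cdot(\cV f(y)-\cV f(0))}{|y|^{n+2\sigma+2}}\,dy,
\end{equation}
which is shown to be positive in the Appendix.

\begin{lem}\label{lem.point}
Let $u$ be a viscous solution with $\nu\le1$, written in a moving frame in which the velocity is $-V$. Let $\zeta\in C_c^\infty$, $\eta\ge0$, and suppose that at some time $\Delta p-\eta\zeta$ attains its minimum at a point, which we take as the origin. Let $\ell$ be the tangent of $v$ there, and put $U=U_\ell$, $f=u-U$, $A=\sup_{B_1}U$. Then, at that point,
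$$
\partial_t\Delta p\ge c\,\cQ(f)-C_\zeta\,\eta\,(1+A+|V(0)|).
$$
\end{lem}

\pf Put $\cI(w,h)=-L\nabla\cdot\big(w\,(\nabla h-\nabla h(0))\big)(0)$. If the field in parentheses is smooth near $0$ and $O(|y|^2)$, an integration by parts gives
\begin{equation}\label{I}
\cI(w,h)=c\ \mbox{p.v.}\int w(y)\,\frac{y\cdot(\nabla h(y)-\nabla h(0))}{|y|^{n+2\sigma+2}}\,dy,\qquad c>0 .
\end{equation}
Let $\nabla P=\cV U$ and $q=p-P$. Applying $-L$ to the equation we get, at the origin,
$$
\partial_t\Delta p=\nu\Delta^2p+V\cdot\nabla\Delta p+\cI(u,P)+\cI(U,q)+\cI(f,q).
$$
The first two terms add up to at least $-C\eta(1+|V(0)|)$. By \eqref{half}, $P$ is convex and affine near $0$, so $\cI(u,P)\ge0$. The last term is $c\,\cQ(f)$. It remains to treat $\cI(U,q)$, and we use three facts.

(i) If $h$ is a quadratic polynomial, then $\cI(U,h)=0$. Indeed, the divergence of $U$ times a linear field has the form $a\,\ell^{-s}$, and \eqref{half2} applies.

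(ii) If $\psi$ is the Newtonian potential with $\Delta\psi=\zeta$, then $|\cI(U,\psi)|\le CA$. To see this, subtract the quadratic Taylor polynomial and use \eqref{I}. The cubic term is odd, and $|U(y)-U(0)|\le CA|y|^\sigma$.

(iii) If $|\nabla h|\le C\jb{y}$ and $\Delta h\ge\Delta h(0)$ in $\{\ell>0\}$, then $\cI(U,h)\ge0$. By (i) we may assume that $h=O(|y|^3)$, so that $h$ is subharmonic in $\{\ell>0\}$. For $\xi>0$ the set $D_\xi=\{\ell(y)>\xi|y|^2\}$ is a ball that contains the origin. By the coarea formula and the expression of the Poisson kernel,
$$
|y|^{-n-2}dy=\frac{|S^{n-1}|}{2\ell(0)}\,d\varpi_\xi\,d\xi\qquad\mbox{in }\{\ell>0\},
$$
where $\varpi_\xi$ is the harmonic measure of $D_\xi$ seen from $0$. When $D_\xi$ has small radius $R$, its center is $O(R^2)$, so the principal value can be taken along these balls. Since $U|y|^{-2\sigma}=\xi^\sigma$ on $\partial D_\xi$, we find
$$
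\cI(U,h)=c\int_0^\infty\xi^\sigma\Big(\int y\cdot\nabla h\,d\varpi_\xi\Big)d\xi,\qquad c>0 .
$$
The inner integral is the derivative at $\lambda=1$ of the harmonic mean of $h$ over $\partial(\lambda D_\xi)$. These balls increase with $\lambda$ and $h$ is subharmonic, so the derivative is nonnegative.

Now $\Delta q=\Delta p$ in $\{\ell>0\}$. Hence (iii) applies to $q-\eta\psi$, and (ii) ends the proof. \qed

\noindent{\sl Proof of Theorem \ref{thm.ab}.} The mollified data satisfy $\Delta p\ge-C_0$, and for viscous solutions $\Delta p\to0$ as $|x|\to\infty$. With $\eta=0$ the lemma shows that $\partial_t\Delta p\ge0$ at a minimum. So the bound persists, and it passes to the limit. \qed

The same lemma gives strict compression away from flat configurations. If $u_k$ is a rescaling \eqref{scale} of $u$ with $\tau=\tau_k\le1$, we put $g_k=\Delta p_k+C_0\tau_k\ge0$.

\begin{lem}\label{lem.strict}
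Assume that $\|u_k(t)\|_*\le C$ and that $u_k(t)\to u_\infty(t)$ weakly, uniformly in $t$. Let $0\le\zeta\in C_c^\infty$ in space-time. Suppose that there is no $(x,t)\in\supp\zeta$ for which $u_\infty(t)=U_\ell$ with $\ell(x)\ge0$. Then $g_k\ge c\,\zeta$ for some $c>0$ and all large $k$.
\end{lem}

\pf If not, $g_k\ge\eta_k\zeta$ fails along a subsequence, with $\eta_k\to0$. We may replace each $u_k$ by a viscous approximation that is so close that this failure and the hypotheses persist, and $V=\cV u_k+o(1)$. Then $g_k-\eta_k\zeta$ has a negative minimum at some $(x_k,t_k)\in\supp\zeta$. By Lemma \ref{lem.point},
$$
\cQ(f)\le C\eta_k(1+A+|V(x_k)|).
$$
We use the bound \eqref{dual} of the Appendix twice. A radial test function on an annulus gives $A\le C(1+\cQ(f)^{1/2})$. Next, $V(x_k)=\kappa\int\chi(|y|)f(y)\,y\,|y|^{-n-2\sigma}dy+O(1+A)$, where $\chi$ is a cutoff and $y=x-x_k$. So $|V(x_k)|\le C(1+\cQ(f)^{1/2})$ as well.

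It follows that $\cQ(f)\to0$ and that $A$ is bounded. By \eqref{dual} again, $f\to0$ weakly on annuli. In the limit $u_\infty(t)=U_\ell$ with $\ell(x)\ge0$ at a point $(x,t)\in\supp\zeta$, a contradiction. \qed

\subsection{Consequences}

\noindent$\bullet$ {\bf Mean values.} There is a probability density $\Pi\le C\jb{y}^{-n-2\sigma}$ such that $Lw\le A$ implies
\begin{equation}\label{mean}
w(x)\le\int\Pi(y)\,w(x+Ry)\,dy+CAR^{2\sigma}\qquad\mbox{for all }R>0,
\end{equation}
see \cite[Section 2]{Si}. Together with Lemma \ref{lem.pos}, this shows that $u$ is continuous up to $t=0$. For a rescaling with $\tau\le1$, put $\Lambda(t)=1+\|u(t)\|_*$. Then \eqref{mean} and \eqref{quad} give, for $\vp$ as in \eqref{quad},
\begin{equation}\label{gron}
u\le C\Lambda\jb{x}^{2\sigma},\qquad \Big|\frac d{dt}\int\vp\,u\,dx\Big|\le C\Lambda\int_{B_{2R}}u\,dx .
\end{equation}

\step{Negative powers.} For $0<\theta<1/\sigma$ and $T<\infty$,
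\begin{equation}\label{entropy}
\sup_{t\le T}\int_{\Omega(t)}u^{-\theta}dx+\int_0^T\!\!\int_{\Omega(t)}u^{-\theta}(\Delta p+C_0)\,dxdt<\infty .
\end{equation}
To see this, use \eqref{renorm} with $F(u)=u(u+\delta)^{-1-\theta}$. Then $H=F-uF'=(1+\theta)u^2(u+\delta)^{-2-\theta}$ lies between $0$ and $(1+\theta)F$, and
$$
\frac d{dt}\int F(u)+\int H(u)(\Delta p+C_0)=C_0\int H(u).
$$
Since $\int u_0^{-\theta}<\infty$, the estimate follows from Theorem \ref{thm.ab}, Gronwall's lemma and Fatou's lemma.

\section{Partial regularity of the free boundary}\label{sec.main}

We can now state the second main result.

\begin{thm}\label{thm.main}
Let $n=2$ or $3$, $0<s\le1/(n+1)$ and $0<\alpha<1-s$. Let $u$ be a vanishing viscosity solution of \eqref{eq} with data satisfying \eqref{data}. For almost every $t>0$ there is a closed set $\Sigma(t)\subset\Gamma(t)$ with
$$
\dim_{\cal H}\Sigma(t)\le n-2+2s
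$$
such that, near every other point of $\Gamma(t)$, the set $\Omega(t)$ is the region on one side of a $C^{1,\alpha}$ hypersurface. At those points $u$ has an expansion of the form \eqref{expan} for small $r$, with $\nabla\ell\ne0$.
\end{thm}

Estimate \eqref{entropy} and Lemma \ref{lem.strict} will show that most points are flat in the sense of $L^1$. To apply Theorem \ref{thm.flat} we must also exclude thin filaments of very low density ahead of the front. This is the purpose of the next two lemmas. We fix a time interval $0<t\le T$.

\subsection{Nondegeneracy}

\begin{lem}\label{lem.nondeg}
There are $M,c>0$ with the following property. If $y\in\supp u(t_0)$ and $R\le c$, there is a connected set of diameter at least $c$ that meets $B_R(y)$ and on which $u(t_0)\ge R^M$.
\end{lem}

\pf We first prove that $\int_{B_R(y)}u(t_0)\,dx\ge R^M$. Suppose not. Put $r=R^N$ and $M=N(n+3)$, with $N$ to be chosen. We rescale with $\tau=1$ along the $r$-path $X$ through $(y,t_0)$, keeping the original time variable. Let $W$ be smooth and positive, with $W=|x|^{-n-2\sigma}$ for $|x|\ge1$, and put
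$$
\lambda(t)=\int\widetilde u\,W\,dx,\qquad \mu(t)=\int\widetilde u\,\jb{x}^{-n-2\sigma-1}dx .
$$
Then $\Lambda$ is comparable to $1+\lambda$. Our assumption gives $\lambda(t_0)\le CR^{-2}$ and $\mu(t_0)\le CrR^{-3}$.

By \eqref{gron}, $|\mu'|\le C\Lambda\mu$. In $\lambda'=-\int\widetilde u\,\nabla W\cdot\cV\widetilde u$, the terms that involve $\widetilde u\chi_{B_2}$ are $O(\Lambda\mu)$, as in \eqref{quad}. The remaining part $f=\widetilde u\chi_{\{|x|>2\}}$ contributes $(n+2\sigma)\cQ(f)+O(\Lambda\mu)$. By \eqref{mellin},
$$
\lambda'\ge c\lambda^2-C\qquad\mbox{as long as }\mu\le1 .
$$
Going backward from $t_0$, this gives $\Lambda(t)\le C+C/(t_0-t+R^2)$, and hence $\mu(t)\le rR^{-C_1}$, with $C_1$ independent of $N$. For $N>C_1$ the condition $\mu\le1$ is never violated, so both bounds hold down to $t=0$.

If $X(0)$ is within distance $\rho$ of $D$, with $r\le\rho\le1$, then \eqref{data} gives $\mu(0)\ge cr/\rho$. So $u_0$ vanishes on the ball of radius $cR^{C_1}$ about $X(0)$. By the bound for $\Lambda$, we can divide $[0,t_0]$ into $O(|\log R|)$ intervals on which Corollary \ref{cor.vac} applies. The radius of the empty ball about $X(t)$ therefore stays above $R^{C_2}$, which exceeds $r$ if $N>C_2$. This contradicts $y\in\supp u(t_0)$.

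Now let $Z=\{d\ge c'R^M\}$ with $c'$ small. Each component of $Z$ has initial mass at least $c$, and the mass outside $Z$ is less than $R^M/2$. By continuity the same holds at a small time $t_1>0$, and $u(t_1)\ge cR^{M\sigma}$ on $Z$. By Lemma \ref{lem.int} the field $-\nabla p$ has a $C^1$ flow in $\Omega$ that transports the mass. Along it $(\log u)'=\Delta p\ge-C_0$, so the trajectories never leave $\Omega$. At time $t_0$ the image of some component of $Z$ must meet $B_R(y)$. It is connected, and $u\ge cR^{M\sigma}\ge R^M$ on it. Its diameter is bounded below because its mass is and $u$ is bounded. \qed

\begin{lem}\label{lem.hair}
Let $n\le3$, $b<2\sigma$, $\ve>0$ and $2\sigma\theta>2-\ve$. Let $w\ge0$ be continuous, with $w\le C\jb{x}^b$ and $Lw\le C$. Let $|y|\le1$ and $\rho,\delta\le1$. If $w\ge\delta$ on a connected set that meets both $B_{2\rho}(y)$ and the complement of $B_{3\rho}(y)$, then
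$$
\int_{B_{4\rho}(y)}w^{-\theta}dx\ge c\,\delta^\ve,
$$
where $c>0$ does not depend on $\delta$.
\end{lem}

\pf Choose $\beta$ with $\max\{b,1\}<\beta<2\sigma$ and $\beta\theta\ge2-\ve$. Let $x\in B_{3\rho}(y)$ be a point of the connected set. For a large fixed $A$, the mean of $w$ over $B_h(x)$ is less than $Ah^\beta$ for all $h\ge\rho$. Let $h<\rho$ be the largest radius at which equality holds. By \eqref{mean}, $w\le Ch^\beta$ in $B_h(x)$. Therefore $h\ge c\,\delta$, and $w$ is positive on a fixed fraction of that ball. Since $n\le3$,
$$
\int_{B_h(x)}w^{-\theta}dx\ge c\,h^{n-\beta\theta}\ge c\,h^{1+\ve}\ge c\,\delta^\ve h .
$$
By Vitali's lemma there is a disjoint family of these balls whose radii add up to at least $\rho/10$. \qed

\subsection{Proof of Theorem \ref{thm.main}}

\noindent$\bullet$ {\bf Choice of constants.} Fix $\eta>0$ and $b\in(2\sigma^2,2\sigma)$. Choose $\ve>0$ and $\theta\in(1,1/\sigma)$ such that
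$$
M\ve<\eta,\qquad 2\sigma\theta>2-\ve,\qquad b\theta-M\ve\ge2\sigma .
$$
Let $m$ be the measure $u^{-\theta}(\Delta p+C_0)\,dxdt$ on $\Omega$. By \eqref{entropy}, almost every $t_0$ satisfies $m(\ren\times[t_0-\tau,t_0])\le C\tau$ for all $\tau\le t_0$, with $C$ depending on $t_0$. We fix such a time. We will show that Theorem \ref{thm.flat} applies around all points of $\Gamma(t_0)$ outside a set of dimension at most $d_0=n-2\sigma+\eta$. The regular points form a relatively open set, so the theorem follows by letting $\eta\to0$ along a sequence.

\step{Degenerate points.} For $x_0\in\Gamma(t_0)$ let $h(r)$ be the mean of $u(t_0)$ over $B_r(x_0)$. Suppose that $h(r)\le Cr^b$ for all $r$. By \eqref{mean} and Lemma \ref{lem.nondeg}, we can apply Lemma \ref{lem.hair} to $r^{-b}u(x_0+rx,t_0)$ with $\delta=r^M$. It gives
$$
\int_{B_{4r}(x_0)}u(t_0)^{-\theta}dx\ge c\,r^{n-b\theta+M\ve}\ge c\,r^{n-2\sigma}
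$$
for all small $r$. By \eqref{entropy} these points form a set of dimension at most $n-2\sigma$.

\step{Points of large compression.} For dyadic $r$ and $\tau$, we restrict $m$ to the times $[t_0-\tau,t_0]$ and push it forward to time $t_0$ along the $r$-paths. This gives a measure $m_{r,\tau}$ on $\ren$ of mass at most $C\tau$. The set
$$
E_{r,\tau}=\{x:\ m_{r,\tau}(B_{4r}(x))\ge\tau r^{d_0}\}
$$
is covered by $Cr^{-d_0}$ balls of radius $8r$. For each $r$ there are $O(|\log r|)$ dyadic values $r^2\le\tau\le t_0$. So the points that belong to one of these sets for arbitrarily small $r$ form a set of dimension at most $d_0$.

\step{Blow-up.} Let $x_0\in\Gamma(t_0)$ be of neither type. Then $r^{-b}h(r)$ is unbounded. We choose dyadic $r_k\to0$ at which it is at least $1$ and at least as large as at all larger dyadic radii. Put $h_k=h(r_k)$ and $\tau_k=r_k^{2\sigma}/h_k\le r_k^{2\sigma-b}$. Let $u_k$ be the rescaling \eqref{scale} along the $r_k$-path through $(x_0,t_0)$. The mean of $u_k(0)$ is $1$ over $B_1$, and at most $CR^b$ over $B_R$ for $R\ge1$.

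For a cutoff $\vp$, let $N(t)=\sup_{R\ge1}R^{-n-b}\int\vp(x/R)u_k\,dx$. By \eqref{gron}, $|N'|\le C(1+N)N$. So $N$ is bounded on an interval $[-T_0,0]$ independent of $k$. On that interval
$$
u_k\le C\jb{x}^b .
$$
This follows from \eqref{mean} for $|x|\le1/r_k$, and from $u_k\le C/h_k$ for larger $|x|$. Taking $T_0\le1$ smaller, we can also ensure two things for $-T_0\le t\le0$: the mass of $u_k$ in $B_2$ is at least $c$, and the rescaled $r_k$-paths that meet $B_3$ end in $B_4$. Since $x_0$ is not a point of large compression and $\theta>1$,
\begin{equation}\label{cost}
\int_{-T_0}^0\int_{B_3}u_k^{-\theta}g_k\,dxdt\le Ch_k^\theta r_k^{-n}\,\tau_kr_k^{d_0}\le Cr_k^\eta .
\end{equation}
We pass to a weak limit $u_\infty$.

\step{The limit is flat.} Suppose that $u_\infty(t)$ is not of the form $U_\ell$ at some time. Then the same holds on an interval. By Lemma \ref{lem.strict}, $g_k\ge c$ on $B_2$ during a smaller interval. There $u_k$ is bounded, and it is positive on a set of measure at least $c$. This contradicts \eqref{cost}.

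So $u_\infty(t)$ is a half-space solution at each time, and it is not zero. By \eqref{half} and the equation, $u_\infty(x,t)=U_\ell(x-Y(t))$ for a fixed $\ell$, where $Y(0)=0$ and $Y'$ is the velocity on the support. By \eqref{mean}, $u_k\le u_\infty+o(1)$ locally uniformly. Together with weak convergence, this gives $\|u_k(t)-u_\infty(t)\|_*\to0$ uniformly in $t$. Since $u_k(0,0)=0$, Lemma \ref{lem.pos} shows that $\ell(0)\le0$. In particular $\ell$ is not constant.

\step{There is no mass ahead of the front.} Suppose that $y_k\in\supp u_k(t_k)$ and $(y_k,t_k)\to(y,\bar t)$, with $|y|\le1$, $\bar t>-T_0$ and $\ell(y-Y(\bar t))<0$. Choose $\rho\le1/4$, and a short interval $I$ just before $\bar t$, such that $\ell(x-Y(t))<0$ on $B_{5\rho}(y)\times I$.

If $I$ is close enough to $\bar t$, Corollary \ref{cor.vac} shows that $\supp u_k(t)$ meets $B_\rho(y)$ for all $t\in I$ and large $k$. Lemmas \ref{lem.nondeg} and \ref{lem.hair} then give
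$$
\int_{B_{4\rho}(y)}u_k(t)^{-\theta}dx\ge c\,r_k^{M\ve}\qquad\mbox{for }t\in I .
$$
By Lemma \ref{lem.strict}, $g_k\ge c$ on $B_{4\rho}(y)$ during a subinterval of $I$. Since $M\ve<\eta$, this contradicts \eqref{cost}. Applied to $y_k=0$, $t_k=0$, the argument shows that $\ell(0)=0$.

\step{Conclusion.} We rotate and rescale by fixed factors so that $\ell=x_n$, and so that the region just studied contains the cylinder of Theorem \ref{thm.flat}. The curve $Y$ is a $1$-path of $u_\infty$. Hence the $1$-paths of $u_k$ through the origin converge to it. In their frames we have $\|u_k(t)-(x_n)_+^\sigma\|_*\to0$. In $B_4$ we also have $u_k\le(x_n)_+^\sigma+o(1)$, and $u_k=0$ for $x_n\le-o(1)$. So the hypotheses of Theorem \ref{thm.flat} hold for large $k$, and $x_0$ is a regular point. \qed

\section{Appendix. The quadratic form}

Let $e(y)=y|y|^{-n-2\sigma-2}$. After symmetrization, the form \eqref{Q} has the kernel
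$$
\tfrac12\big[\nabla K(y-z)\cdot(e(y)-e(z))+\nabla K(z)\cdot e(y)+\nabla K(y)\cdot e(z)\big].
$$
This is bounded by $C(|y||z|)^{-n-2\sigma}\big(1+(|y|/|y-z|)^{n-2s}\big)$. Thus $\cQ$ is defined, and continuous under dominated convergence, for measurable $f$ with $|f|\le C\min\{|y|^2,|y|^b\}$, $b<2\sigma$. We expand in orthonormal spherical harmonics $Y$, of degree $l=l(Y)$:
$$
f(y)=|y|^{2\sigma}\sum_YF_Y(\log|y|)\,Y(y/|y|).
$$

\begin{lem}
Under condition \eqref{range} there are $c,c_l>0$ such that
\begin{equation}\label{mellin}
\cQ(f)\ge c\Big(\int\frac{f\,dy}{|y|^{n+2\sigma}}\Big)^2+\sum_Yc_l\int\jb{k}^{-3}|\widehat F_Y(k)|^2dk .
\end{equation}
In particular, for every $Y$ and every Schwartz function $\psi$ on the line,
\begin{equation}\label{dual}
\Big|\int f(y)\,Y(y/|y|)\,\psi(\log|y|)\,\frac{dy}{|y|^{n+2\sigma}}\Big|\le C_{Y,\psi}\,\cQ(f)^{1/2}.
\end{equation}
\end{lem}

\pf By approximation, Fatou's lemma and orthogonality, we may assume that $f\in C_c^\infty(\ren\setminus\{0\})$ has a single component $F$. The formula for the Fourier transform of homogeneous functions \cite[Chapter IV]{SW} gives $K*(|y|^{z-2s}Y)=S(z)|y|^zY$ for $2s-n-l<\operatorname{Re}z<l$, where
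$$
S(z)=4^{-s}\,\frac{\Gamma(\frac{l-z}2)\ \Gamma(\frac{n+l+z}2-s)}{\Gamma(\frac{l-z}2+s)\ \Gamma(\frac{n+l+z}2)} .
$$
Subtracting from $K*f$ its affine Taylor polynomial amounts to moving the Mellin contour into the strip $1<\operatorname{Re}z<2$. The operator $y\cdot\nabla$ acts as multiplication by $z$. We apply Plancherel's theorem and let $\operatorname{Re}z\to2$. This gives
$$
\cQ(f)=\varrho\,|\widehat F(0)|^2+\frac1{2\pi}\int\operatorname{Re}\big[(2+ik)S(2+ik)\big]\,|\widehat F(k)|^2dk,
$$
where $\varrho=\lim_{z\to2}(2-z)S(z)$. This number is positive for $l=0,2$ and zero otherwise. For $l=0$ it yields the first term of \eqref{mellin}.

It remains to study the phase of the symbol. Let $k=2\xi>0$, and put
$$
a=\tfrac{l-2}2,\qquad a'=\tfrac{n+l+2}2-s,\qquad N=\lceil n/2\rceil+2,\qquad P(x)=\frac\xi{x^2+\xi^2}.
$$
The series for the logarithmic derivative of the Gamma function gives
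$$
\arg S(2+ik)=\int_0^s\sum_{j\ge0}\big(P(a+j+h)-P(a'+j+h)\big)\,dh .
$$
This is positive, because $0\le a+1\le a'$ and $P$ decreases on $[0,\infty)$. Since $a+N\ge a'+s$, it is at most
$$
\sum_{j<N}\int_0^sP(a+j+h)\,dh-c_l\,\xi\jb{\xi}^{-4}.
$$
Now $2a$ is an integer and $s\le1/2$. So the $N$ intervals $[a+j,a+j+s]$ do not overlap, even after we reflect the negative ones. Their total length is $Ns\le1$. Hence the sum is at most $\int_0^1P=\pi/2-\arg(2+ik)$, and
$$
0<\arg\big[(2+ik)S(2+ik)\big]\le\frac\pi2-c_l\,\xi\jb{\xi}^{-4}.
$$
As $k\to\infty$, $|S|$ is comparable to $k^{-2s}$. As $k\to0$, it is comparable to $1/k$ for $l=0,2$, while $S(2)>0$ for the other degrees. In all cases the real part is at least $c_l\jb{k}^{-3}$. Finally, \eqref{dual} follows by the Cauchy--Schwarz inequality. \qed

\section{Comments and extensions}

\noindent{\bf Higher dimensions.} The restriction $n\le3$ is used only in Lemma \ref{lem.hair}. In any dimension, under \eqref{range}, the proof gives a half-space blow-up at every point that is neither degenerate nor of large compression. For $n\ge4$ the integral of $u^{-\theta}$ is too weak to detect thin filaments, and we have not proved partial regularity.

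\medskip

\noindent{\bf Larger $s$.} Theorem \ref{thm.flat} holds for all $s$. Condition \eqref{range} comes from the positivity of $\cQ$, and we do not know whether Theorem \ref{thm.main} holds without it. The case $n=2$, $s=1/2$ is of particular interest.

\medskip

\noindent{\bf The singular set.} Two colliding fronts should meet along a set of dimension $n-2$ during an interval of time. We therefore expect that the bound $n-2+2s$ cannot be lowered below $n-2$. We do not know if the excess $2s$, or the exceptional set of times, can be removed.

\medskip

\noindent{\bf Higher regularity.} The limit $\alpha<1-s$ appears because we treat the strain produced by distant mass as an error. Letting the planes follow that strain should lead to smoothness of the regular part. We have not carried this out.

\medskip

\noindent{\bf Uniqueness.} None of the proofs uses uniqueness. Theorem \ref{thm.main} holds for every limit of the viscous approximations.

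\noindent 2020 {\bf Mathematics Subject Classification.} 35R35, 35K65, 35R11, 76S05.

\noindent{\bf Keywords.} Porous medium equation, fractional pressure, free boundary, improvement of flatness, partial regularity.

\end{document}
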